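\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{examples}[definition]{Examples}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Bis}{\operatorname{Bis}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\renewcommand\theenumi{\alph{enumi}}
\renewcommand\labelenumi{\rm{\theenumi})}

\begin{center}
{\Large\bf Property (T) for the group of a singular foliation}
\end{center}
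\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
The flows along a singular foliation of a closed manifold generate a closed group of diffeomorphisms. Assuming that no leaf is a point, we prove that this group has Kazhdan's property (T) exactly when no leaf has dimension one, and that it then has a finite Kazhdan set. The foliation need not be finitely generated. The same criterion holds for groups of bisections of Lie groupoids. In particular, the identity component of the automorphism group of a principal bundle over a closed manifold of dimension at least two has property (T), whatever the structure group.
\end{abstract}

\section*{Introduction}

A topological group has \emph{property (T)} if there are a compact subset $Q$ (a \emph{Kazhdan set}) and $\varepsilon>0$ with the following property: a unitary representation has a non-zero invariant vector as soon as some unit vector is moved by less than $\varepsilon$ by every element of $Q$. Outside the locally compact case, the classical examples are of two kinds:
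\begin{itemize}
\item loop groups and other current groups of higher rank, treated through bounded generation (Shalom \cite{Sh}, Cornulier \cite{Co});
\item the unitary group of a Hilbert space and, more generally, Roelcke precompact Polish groups (Bekka \cite{Be}, Ibarluc\'{\i}a \cite{Ib}).
\end{itemize}
In the other direction, unbounded cocycles are known for the current groups of $SL_2(\R)$ \cite{VGG} and for the diffeomorphism group of the circle \cite{PS,Na}.

Here we ask which singular foliations have a group with property (T). This group mixes the two situations just mentioned: it acts by diffeomorphisms along each leaf, and looks like a current group in the transverse directions. For regular foliations its algebraic structure has been studied, notably by Rybicki \cite{Ry}, but we know of no published answer to our question even in that case.

\medskip Let $M$ be a closed manifold and $\cF$ a module of vector fields on $M$, or more generally of sections of the Lie algebroid of a Lie groupoid over $M$. Let $G$ be the closed group generated by the flows of the elements of $\cF$, with the $C^\infty$ topology. The orbits of these flows are the leaves. We prove:
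\begin{itemize}
\item For every $\cF$, the subgroup supported in a compact set which meets only leaves of dimension at least two has relative property (T) in $G$ (Theorem \ref{relative}).
\item If some non-empty compact set is a union of leaves of dimension one, then $G$ has an affine isometric action on a Hilbert space without fixed point (Proposition \ref{liouville}).
\item Consequently, \emph{if no leaf is a point, $G$ has property (T) if and only if no leaf has dimension one}, and the Kazhdan set can then be taken finite (Theorem \ref{main}).
\item In that case some Laplacian $-\sum_j X_j^2$, with finitely many $X_j\in\cF$, has a spectral gap which is uniform over all unitary representations of $G$ (Corollary \ref{gap}).
\end{itemize}

When $\cF$ consists of all vector fields, $G$ is the identity component of $\Diff(M)$. Our criterion says that, in the general case, the transverse structure, the holonomy, the isotropy and the jumps in the dimension of the leaves play no role. Leaves of dimension zero are different: the answer then depends on the isotropy, and we do not classify that case (Remark \ref{points}).

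\medskip Several ingredients are classical. We start from the relative property (T) of $SL_2(\Z)\ltimes\R^2$ in the spectral form used in \cite{Bu,Sh}, and from Mautner's lemma. Commuting conjugates are a standard tool for diffeomorphism groups \cite{BIP}. Projections attached to open sets go back to Ismagilov \cite{Is}. Our local charts come from the splitting argument for singular foliations \cite[\S1]{AS}, and our cocycle is an average of the Liouville cocycle of \cite{PS,Na}. We do not use bounded generation. It is replaced by Lemma \ref{amplify} locally, and by the commutation of the projections globally.

\bigskip Here is the plan.
\begin{itemize}
\item Section 1 contains two lemmas on unitary representations of an arbitrary topological group.
\item In section 2 we define the group of a foliation and construct charts containing two commuting leafwise directions.
\item In section 3 we control all flows along these two directions by finitely many elements.
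\item In section 4 we show that a vector fixed by those flows is also fixed by the flows in the remaining directions.
\item In section 5 we glue the local estimates.
\item Section 6 deals with leaves of dimension one and completes the proof of the criterion.
\item Section 7 gives applications.
\end{itemize}

\section{Controlled subsets of a topological group}

Let $G$ be a topological group. All representations are unitary and strongly continuous.

\subsection{Definition and first properties}

For a representation $\pi$, a vector $v$ and a subset $B\subset G$, put
$$|v|_B=\sup_{g\in B}\|\pi(g)v-v\|.$$
If $H$ is a subgroup, let $P_H$ be the orthogonal projection onto the $H$-fixed vectors. Since $P_Hv$ lies in the closed convex hull of $\pi(H)v$, we have
\begin{equation}\label{dist}
\|v-P_Hv\|\le |v|_H\le 2\|v-P_Hv\|.
\end{equation}

Fix a subset $E\subset G$. From section 2 on, it will be the set of time-one flows.

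\begin{definition}
A subset $B\subset G$ is \emph{controlled} if there are a finite set $Q\subset E$ and $C>0$ such that $|v|_B\le C|v|_Q$ for every representation and every vector $v$.
\end{definition}

Subsets, inverses, finite unions and finite products of controlled sets are controlled. Two further facts follow from (\ref{dist}).
\begin{itemize}
\item Let $H,H'$ be subgroups such that, in every representation, the $H$-fixed vectors are $H'$-fixed. If $H$ is controlled, so is $H'$.
\item If $G$ itself is controlled, then $Q$ is a Kazhdan set, with $\varepsilon=1/C$.
\end{itemize}

\subsection{Two lemmas}

The first lemma is well known (cf.\ \cite{Bu,Sh}).

\begin{lemma}\label{plane}
Let $\iota:\R^2\to G$ be a continuous homomorphism. Suppose that $a,b\in E$ normalize its image and act on it through the matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. Then $\iota(\R^2)$ is controlled.
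\end{lemma}

\begin{proof}
The space of $\iota(\R^2)$-fixed vectors is stable under $a$ and $b$. If the conclusion fails, there are therefore representations, and unit vectors $v_k$ orthogonal to these spaces, with $|v_k|_{\{a,b\}}\to0$. The spectral measures of the $v_k$ are probabilities on $\R^2\setminus\{0\}$, asymptotically invariant in total variation under the dual matrices. A weak limit of their images on the projective line is invariant under both matrices. But each matrix preserves only the Dirac mass at its fixed point, and the two fixed points differ.
\end{proof}

\begin{lemma}\label{amplify}
Let $K\subset G$ be a subgroup generated by a symmetric set $S$ containing $1$. Let $f_1,f_2,\ldots\in G$ be such that the subgroups $f_iKf_i^{-1}$ commute with each other. Let $B$ consist of the $f_i$ and of all the products
$$\prod_{i=1}^N f_is_if_i^{-1}\qquad(N\ge1,\ s_i\in S).$$
Then $\|v-P_Kv\|\le2|v|_B$ for every representation and every vector $v$.
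\end{lemma}

\begin{proof}
Put $\delta=|v|_B$. Take a non-empty finite symmetric subset $S_0\subset S$ and set
$$R=\frac12\Big(1+\frac1{|S_0|}\sum_{s\in S_0}\pi(s)\Big).$$
Then $0\le R\le1$, and the vectors fixed by $R$ are those fixed by $S_0$. For $0<\eta<1$, let $T$ be the spectral projection of $R$ on $[0,1-\eta]$. Let $R_i$ and $T_i$ be the conjugates of $R$ and $T$ by $\pi(f_i)$. All these conjugates commute.

The vector $w=R_1\cdots R_Nv$ is a convex combination of vectors $\pi(g)v$ with $g\in B$, so $\|w-v\|\le\delta$. By the joint spectral theorem,
$$\sum_{i=1}^N\|T_iw\|^2\le C_\eta\|v\|^2,\qquad C_\eta=\sup_{k\ge0}k(1-\eta)^{2k}.$$
Hence $\|T_iw\|\le (C_\eta/N)^{1/2}\|v\|$ for some $i\le N$. For this $i$,
$$\|Tv\|\le\|T_iv\|+\delta\le (C_\eta/N)^{1/2}\|v\|+2\delta.$$
Let $N\to\infty$ and then $\eta\to0$. We find that $v$ is within $2\delta$ of the $S_0$-fixed vectors. As $S_0$ increases, the projections onto these spaces decrease strongly to $P_K$.
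\end{proof}

\section{Singular foliations and their groups}

\subsection{Bisections}

Let $\cG$ be a Hausdorff Lie groupoid over a closed manifold $M$, with Lie algebroid $A$ and anchor $\rho$. Its group of bisections $\Bis(\cG)$ carries the $C^\infty$ topology. It acts on $M$, and on $\Gamma(A)$ by the push-forward $\Ad$. The main example is the pair groupoid, for which $A=TM$ and $\Bis(\cG)=\Diff(M)$. A reader interested only in diffeomorphisms may keep to this case.

Every $X\in\Gamma(A)$ generates a one-parameter group $\exp(tX)$, and $\exp$ is continuous. We use two standard approximations, both valid in the $C^\infty$ topology:
\begin{itemize}
\item $\exp(X+Y)=\lim_k\big(\exp(X/k)\exp(Y/k)\big)^k$;
\item the time-one flow of a smooth time-dependent section $X_t$ is a limit of products of elements $\exp(X_t/k)$.
\end{itemize}

\subsection{Foliations}

\begin{definition}
A \emph{singular foliation} is a closed $C^\infty(M)$-submodule $\cF\subset\Gamma(A)$ which is stable under $\Ad(\exp X)$ for all $X\in\cF$. Its \emph{leaves} are the orbits in $M$ of the group generated by $E=\exp\cF$. The \emph{group} of $\cF$ is the closure $G$ of that group in $\Bis(\cG)$.
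\end{definition}

By the orbit theorem \cite{Su}, the leaves are immersed submanifolds, with tangent spaces $\rho(\cF)_y$.

\begin{remark}\label{anymodule}
The closedness and invariance assumptions cost nothing. Let $\cM\subset\Gamma(A)$ be any submodule, and $G_0$ the group generated by $\exp\cM$. The closed span $\cF$ of $\Ad(G_0)\cM$ is a module, and $\exp\cF\subset\overline{G_0}$. So $\cF$ is a singular foliation with group $\overline{G_0}$, and its leaves are the orbits of $G_0$. In particular our results apply to the finitely generated foliations of \cite{AS} and to the singular subalgebroids of \cite{Za}.
\end{remark}

For an open set $U\subset M$, let $G_U$ be the closed subgroup generated by the $\exp X$, where $X\in\cF$ has compact support in $U$. We write $P_U$ for $P_{G_U}$. Note that $gG_Ug^{-1}=G_{g(U)}$ for $g\in G$.

Given a vector $v$ in a representation of $G$, put
$$\cF_v=\{X\in\cF;\ \pi(\exp tX)v=v\hbox{ for all }t\in\R\}.$$
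This is a closed linear subspace, by the first approximation above. It is stable under $\Ad(\exp X)$ for $X\in\cF_v$. Differentiating, we see that $\cF_v$ is a \emph{closed Lie subalgebra}.

\begin{lemma}\label{substitute}
Let $t\mapsto Y_t$ be a smooth map $\R^k\to\cF$, and let $\tau:M\to\R^k$ be smooth. Then the section $y\mapsto Y_{\tau(y)}(y)$ belongs to $\cF$.
\end{lemma}

\begin{proof}
After a cut-off in $t$, we may take $Y_t$ periodic. Its Fourier coefficients lie in $\cF$ and decrease rapidly. Substituting $t=\tau(y)$ in the Fourier series gives a convergent series of elements of $\cF$.
\end{proof}

\subsection{Boxes}

Put $I=(-10,10)$.

\begin{definition}
A \emph{box} is a chart $O=I^2\times D$, where $D$ is an open ball of dimension $\dim M-2$, together with $e_1,e_2\in\cF$ satisfying on $O$
$$\rho(e_1)=\partial_1,\qquad\rho(e_2)=\partial_2,\qquad[e_1,e_2]=0.$$
The coordinates are written $(x,z)=(x_1,x_2,z)$, and $\partial_i=\partial/\partial x_i$.
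\end{definition}

\begin{lemma}\label{box}
Every point whose leaf has dimension at least two is the centre of a box.
\end{lemma}

\begin{proof}
Choose $e_1\in\cF$ whose anchor does not vanish at the point, and a chart in which $\rho(e_1)=\partial_1$. Choose $X\in\cF$ whose anchor at the point is independent of $\partial_1$. Subtracting a multiple of $e_1$, we may assume $\rho(X)x_1=0$ near the point.

Let $e_2$ be a cut-off of the section $y\mapsto\big(\Ad(\exp x_1(y)e_1)X\big)(y)$. It lies in $\cF$ by Lemma \ref{substitute}. Near the point, it commutes with $e_1$ and agrees with $X$ on $\{x_1=0\}$. Its anchor is thus independent of $x_1$, tangent to the level sets of $x_1$, and non-zero. Straighten it on $\{x_1=0\}$, shrink the chart, and rescale $e_1$, $e_2$ and the coordinates.
\end{proof}

Fix a box. A vector field $Y=f_1\partial_1+f_2\partial_2$ with compact support in $O$ is called \emph{horizontal}. We identify it with $f_1e_1+f_2e_2\in\cF$.

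This identification extends to groups. For $y=(x,z)$ and $y'=(x',z)$ in $O$, let $\theta(y',y)\in\cG$ be the value at $y$ of the bisection $\exp((x'_1-x_1)e_1)\exp((x'_2-x_2)e_2)$. Since $e_1$ and $e_2$ commute on $O$, we have $\theta(y'',y')\theta(y',y)=\theta(y'',y)$. So a compactly supported diffeomorphism $h$ of $O$ which preserves $z$ defines a bisection, equal to $y\mapsto\theta(h(y),y)$ on $O$ and trivial elsewhere. This is a group homomorphism, compatible with exponentials. Relations between horizontal flows may therefore be checked among diffeomorphisms of $O$.

\section{The horizontal directions}

Throughout this section a box is fixed.

\subsection{Shears}

On the interval $-1<s<1$, consider the coordinates $w=s/(1-s^2)$ and $r=\sinh w$. We have
$$\partial_r=\frac{(1-s^2)^2}{(1+s^2)\cosh w}\,\partial_s,\qquad
r\partial_r=\frac{(1-s^2)^2\tanh w}{1+s^2}\,\partial_s.$$
Both fields are smooth on $[-1,1]$ and vanish at the end points. The first one is flat there, so it extends by zero to a smooth field on $\R$.

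\begin{definition}
A function $\zeta$ on $\R$ is \emph{standard}, with support $[p,q]$, if $\zeta\partial_s$ is the image of $\partial_r$ under an increasing diffeomorphism $[-1,1]\to[p,q]$, extended by zero.
\end{definition}

Any positive smooth function on a compact subinterval of $(p,q)$ is the restriction of such a $\zeta$. Indeed, it prescribes the diffeomorphism only on a compact subinterval.

\begin{proposition}\label{shears}
Let $\zeta$ be standard with support $[p,q]\subset I$, and let $L\subset I\times D$ be compact. Then the abelian group
$$\big\{\exp\big(h(x_2,z)\,\zeta(x_1)\,\partial_1\big);\ h\in C^\infty(I\times D),\ \supp h\subset L\big\}$$
is controlled. The same holds with the indices $1$ and $2$ exchanged.
\end{proposition}

\begin{proof}
Choose a compact interval $J\subset I$ and $\chi_0,\chi\in C_c^\infty(D)$ such that $L\subset J\times\{\chi_0=1\}$ and $\chi=1$ on $\supp\chi_0$.

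Consider the closed annulus $S^1\times[-1,1]$, with points $(u,s)$ and $u=(\cos\vartheta,\sin\vartheta)$. Embed it in $I^2$ so that the part $\pi/4\le\vartheta\le3\pi/4$ goes onto the rectangle $[p,q]\times J$ by a product map, carrying $\partial_r$ to $\zeta(x_1)\partial_1$. This is done by joining the top of the rectangle to its bottom with a band.

The group $SL_2(\R)$ acts on the open annulus by
$$g(u,r)=\big(gu/|gu|,\ r/|gu|\big).$$
The infinitesimal generators have the form $\alpha(\vartheta)\partial_\vartheta+\beta(\vartheta)r\partial_r$. They are therefore smooth on the closed annulus and tangent to its boundary. For $\lambda\in\R^2$ put
$$\iota(\lambda)=\exp\big(\chi_0(z)\langle\lambda,u\rangle\partial_r\big),$$
the field being extended by zero outside the annulus. Conjugation by $g$ takes the translation $r\mapsto r+\langle\lambda,u\rangle$ to the one associated with ${}^tg^{-1}\lambda$.

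Take the two unipotent generators whose time-one maps act on $\lambda$ by the matrices of Lemma \ref{plane}. Extend them to compactly supported fields on $I^2$, and multiply by $\chi(z)$. Their time-one maps $a,b\in E$ satisfy the hypothesis of that lemma, so $\iota(\R^2)$ is controlled.

It remains to show that a vector $v$ fixed by $\iota(\R^2)$ is fixed by $\exp(h\partial_r)$, where $h$ is now viewed as a function of $(\vartheta,z)$. Let $Y$ be a horizontal field equal to $-(h/\sin\vartheta)\partial_\vartheta$ on the product of the closed annulus with $D$. Put $\tau_t=\iota(t,0)$, which adds $t\chi_0(z)\cos\vartheta$ to $r$. Then $(\tau_t)_*Y=Y+th\partial_r$, whence
$$\tau_t\exp(Y/t)\tau_t^{-1}=\exp(Y/t+h\partial_r)\longrightarrow\exp(h\partial_r)\qquad(t\to\infty).$$
The left-hand side moves $v$ by $\|\pi(\exp(Y/t))v-v\|$, which tends to $0$.
\end{proof}

\subsection{All horizontal flows}

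Let $D'$ be a concentric open ball with $\overline{D'}\subset D$, and put $W=(-\frac12,\frac12)^2\times D'$.

\begin{proposition}\label{horizontal}
The group generated by the flows of the horizontal fields with compact support in $W$ is controlled.
\end{proposition}

\begin{proof}
Choose standard functions as follows:
\begin{itemize}
\item $\zeta_0\partial_s=\partial_r$, with support $[-1,1]$;
\item $\zeta_1$ and $\zeta_2$, with support $[-2,2]$, equal to $1$ and to $2+s^3$ on $[-1,1]$;
\item $\eta$, with support $[-9,9]$, equal to $1$ on $[-3,3]$.
\end{itemize}
Let $\chi(x_2,z)$ have compact support in $I\times D$ and equal $1$ on $[-2,2]\times\overline{D'}$. Set
$$F=\exp\big(5\chi\,\eta(x_1)\partial_1\big),\qquad\alpha=\exp\big(\tfrac12x_2\chi\,\eta(x_1)\partial_1\big).$$
These two elements commute. By Proposition \ref{shears}, they generate a controlled group.

Let $S$ consist of the shears
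\begin{equation}\label{gens}
\exp\big(h(x_1,z)\,\zeta_j(x_2)\,\partial_2\big),\qquad j=0,1,2,\quad h\in C_c^\infty((-1,1)\times D'),
\end{equation}
and of their conjugates by $\alpha$. Let $K$ be the group they generate.

\emph{The group $K$ is controlled.} Its elements are supported in $[-2,2]^2\times D'$, and the images of this set under the $F^i$ are disjoint. So the groups $F^iKF^{-i}$ commute with each other. The conjugate of a shear (\ref{gens}) by $F^i$ has the same form, with $h$ now supported in $[-9,9]\times\overline{D'}$.

Consider a product $\prod_iF^is_iF^{-i}$ with $s_i\in S$. Its factors commute. Sort them according to the index $j$ and to the presence of $\alpha$. The product then becomes a product of three such shears and of the $\alpha$-conjugates of three others. By Proposition \ref{shears}, all these products form a controlled set. Lemma \ref{amplify}, with $f_i=F^i$, shows that $K$ is controlled.

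\emph{A vector $v$ fixed by $K$ is fixed by the horizontal flows in $W$.} Let $\mathfrak a$ be the set of fields $\xi(x_2)\partial_2$, supported in $[-2,2]$, such that $h\xi\partial_2\in\cF_v$ for every $h\in C_c^\infty((-1,1)\times D')$. Every such $h$ is a product of two functions of the same kind, so $\mathfrak a$ is a closed Lie algebra. It contains the three fields $\zeta_j\partial_2$.

The fields $\partial_s$ and $s^3\partial_s$ generate all polynomial fields. Hence the restrictions to $[-1,1]$ of the elements of $\mathfrak a$ are dense among smooth fields. As $\partial_r$ is supported in $[-1,1]$, it follows that $[\partial_r,\xi]\in\mathfrak a$ for every smooth field $\xi$ on $[-1,1]$. Take $\xi=k(r)\partial_r$ with $k'\in C_c^\infty(\R)$; then $[\partial_r,\xi]=k'(r)\partial_r$. Thus $\mathfrak a$ contains every field with compact support in $(-1,1)$.

By density of tensor products, $\cF_v$ contains $f\partial_2$ for all $f\in C_c^\infty(W_1)$, where $W_1=(-1,1)^2\times D'$. The same argument, conjugated by $\alpha$, shows that it contains $f\,(\partial_2+\frac12\partial_1)$ for all $f\in C_c^\infty(\alpha W_1)$. Since $W\subset W_1\cap\alpha W_1$, the result follows.
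\end{proof}

\section{The transverse directions}

The rest of $\cF$ may be arbitrarily complicated, and need not be finitely generated. We show that it requires no further element of the Kazhdan set.

Let $B=\Sigma\times D''$ be a subset of a box, where $\Sigma\subset I^2$ is an open square with sides parallel to the axes and $D''\subset D$ is an open ball.

\begin{proposition}\label{transverse}
Let $v$ be a vector such that $\cF_v$ contains all horizontal fields with compact support in $B$. Then $v$ is fixed by $G_B$.
\end{proposition}

Call a section $Z$ of $A$ over $O$ \emph{transverse} if:
\begin{itemize}
\item $[e_i,Z]=0$ and $\rho(Z)x_i=0$ for $i=1,2$;
\item $Z$ vanishes for $z$ outside a compact subset of $D''$;
\item $\varphi(x)Z\in\cF$ for every $\varphi\in C_c^\infty(\Sigma)$.
\end{itemize}
The proposition follows at once from the next two lemmas, since $\cF_v$ is a closed subspace.

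\begin{lemma}
Every $X\in\cF$ with compact support in $B$ lies in the closed span of the horizontal fields with compact support in $B$ and of the sections $\varphi(x)Z$, with $\varphi\in C_c^\infty(\Sigma)$ and $Z$ transverse.
\end{lemma}

\begin{proof}
Subtracting a horizontal field, we may assume $\rho(X)x_i=0$ for $i=1,2$. The operators $[e_i,\cdot\,]$ form a flat connection on $A$ along the squares $I^2\times\{z\}$. For $c\in\Sigma$, let $Z_c$ be the parallel section equal to $X$ on $\{c\}\times D$. Its value at $(x,z)$ is that of
$$\Ad\big(\exp((x_1-c_1)e_1)\exp((x_2-c_2)e_2)\big)X.$$
By Lemma \ref{substitute}, $\varphi Z_c\in\cF$ for all $\varphi\in C_c^\infty(\Sigma)$. The components of $\rho(Z_c)$ do not depend on $x$, so $Z_c$ is transverse.

The family $Z_c$ is smooth and compactly supported in $c\in\Sigma$. Expand it in a real Fourier series $Z_c=\sum_k\epsilon_k(c)Z^k$ on $\Sigma$. The $Z^k$ are transverse, because $\cF$ is closed. Now $X(x,z)=Z_x(x,z)$. Hence $X=\sum_k\chi(x)\epsilon_k(x)Z^k$, where $\chi\in C_c^\infty(\Sigma)$ equals $1$ on the projection of $\supp X$.
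\end{proof}

\begin{lemma}
Let $v$ be as in Proposition \ref{transverse}. If $Z$ is transverse and $\varphi\in C_c^\infty(\Sigma)$, then $\varphi Z\in\cF_v$.
\end{lemma}

\begin{proof}
Put $T(\varphi)=\exp(\varphi Z)$. The sections $\varphi Z$ commute, so $T$ is a homomorphism on $C_c^\infty(\Sigma)$.

Let $\psi$ be the end point of a compactly supported isotopy of $\Sigma$, generated by fields $Y_t$. Take $\chi\in C_c^\infty(D'')$ equal to $1$ near the projection of $\supp Z$, and let $\hat\psi\in G$ be the time-one flow of $\chi(z)Y_t$. Then $\hat\psi$ fixes $v$. Moreover $[\chi Y_t,\varphi Z]=(Y_t\varphi)Z$, which gives
\begin{equation}\label{conj}
\hat\psi\,T(\varphi)\,\hat\psi^{-1}=T(\varphi\circ\psi^{-1}).
\end{equation}

Now fix $\varphi$, and a compact rectangle $R\subset\Sigma$, with sides parallel to the axes, containing $\supp\varphi$ in its interior. Choose $\varphi_0\in C_c^\infty(\Sigma)$ equal to $x_1$ on $R$, and $c>0$ with $c\|\partial_1\varphi\|_\infty<1$. Choose also maps $\psi_1,\psi_2,\ldots$ as above, of the form $(x_1,x_2)\mapsto(x_1,\lambda_i(x_2))$ near $\supp\varphi$, which send $\supp\varphi$ into disjoint horizontal strips of $R$. The functions $\varphi_i=\varphi\circ\psi_i^{-1}$ have disjoint supports, and $\|\partial_1\varphi_i\|_\infty=\|\partial_1\varphi\|_\infty$.

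Let $\varepsilon>0$, and consider a finite sum $\Phi=\sum_it_i\varphi_i$ with $|t_i|\le c\varepsilon$. We have $\|\partial_1\Phi\|_\infty<\varepsilon$. Therefore
$$\psi(x)=\big(x_1+\Phi(x)/\varepsilon,\ x_2\big)$$
is the end point of an isotopy supported in $R$, and $\Phi=\varepsilon\varphi_0\circ\psi-\varepsilon\varphi_0$. By (\ref{conj}), $T(\Phi)=\hat\psi^{-1}T(\varepsilon\varphi_0)\hat\psi\,T(-\varepsilon\varphi_0)$. Hence
$$\|\pi(T(\Phi))v-v\|\le2\|\pi(T(\varepsilon\varphi_0))v-v\|.$$
Apply Lemma \ref{amplify} with $K=T(\R\varphi)$, $S=\{T(t\varphi);\ |t|\le c\varepsilon\}$ and $f_i=\hat\psi_i$. We get
$$\|v-P_Kv\|\le4\|\pi(T(\varepsilon\varphi_0))v-v\|.$$
The right-hand side tends to $0$ with $\varepsilon$.
\end{proof}

Call \emph{cylinder} a subset $V=\{|x|<\frac12\}\times D'$ of a box, with $D'$ as in \S3.2. Combining Propositions \ref{horizontal} and \ref{transverse}, we obtain:

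\begin{corollary}\label{local}
If $V$ is a cylinder, then $G_V$ is controlled.\hfill$\square$
\end{corollary}

\section{From local to global}

A group generated by finitely many controlled subgroups need not be controlled. In our situation it is, because the corresponding projections commute.

\begin{lemma}\label{commute}
Let $V$ be a cylinder and $U\subset M$ any open set. In every representation of $G$, the projections $P_V$ and $P_U$ commute.
\end{lemma}

\begin{proof}
Let $v$ be fixed by $G_U$, and put $w=P_Vv$. We must show that $w$ is fixed by $G_U$. By a partition of unity, it is enough to find, for each $y\in U$, a neighbourhood $B\subset U$ of $y$ such that $G_B$ fixes $w$. Note that
\begin{equation}\label{move}
\pi(g)w=P_{g(V)}v\qquad(g\in G_U).
\end{equation}

If $y\notin\overline V$, take $B$ disjoint from $\overline V$. Then $g(V)=V$ for $g\in G_B$, and (\ref{move}) applies.

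If $y\in\overline V$, take $B=\Sigma\times D''\subset U$ as in section 4, in the box which defines $V$. Let $Y$ be a horizontal field with compact support in $B$ such that $Y(|x|^2)\ge0$ wherever $|x|=\frac12$. For $t\ge0$, the map $g=\exp(tY)$ preserves $z$ and sends $\{|x|\ge\frac12\}$ into itself. So $g(V)\supset V$, whence $P_{g(V)}\le P_V$. By (\ref{move}), $\pi(g)w=P_{g(V)}w$. A projection which does not shorten $w$ fixes it, so $\pi(g)w=w$. Thus $Y\in\cF_w$.

Every horizontal field with compact support in $B$ is a difference of two such fields: add and subtract a large multiple of $\chi\,(x_1\partial_1+x_2\partial_2)$, where $\chi\in C_c^\infty(B)$ is non-negative and equals $1$ on its support. By Proposition \ref{transverse}, $G_B$ fixes $w$.
\end{proof}

The proof requires no information on how the leaves meet the part $\{|x|\le\frac12\}\times\partial D'$ of the boundary of $V$. This is what allows arbitrary singularities.

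\begin{theorem}\label{relative}
Let $\cF$ be any singular foliation. Let $U\subset M$ be an open set whose closure meets only leaves of dimension at least two. There exist $X_1,\ldots,X_N\in\cF$ and $C>0$ such that, for every representation $\pi$ of $G$ and every vector $v$,
$$\|v-P_Uv\|\le C\max_j\|\pi(\exp X_j)v-v\|.$$
\end{theorem}

\begin{proof}
By Lemma \ref{box}, we may cover $\overline U$ by cylinders $V_1,\ldots,V_m$. By Lemma \ref{commute}, the vector $w=P_{V_1}\cdots P_{V_m}v$ is fixed by every $G_{V_i}$. A partition of unity shows that it is fixed by $G_U$. Hence
$$\|v-P_Uv\|\le\|v-w\|\le\sum_i\|v-P_{V_i}v\|,$$
and Corollary \ref{local} concludes the proof.
\end{proof}

\section{Leaves of dimension one}

\subsection{An averaged Liouville cocycle}

A leaf of dimension one need not be closed, so $G$ need not act on a circle. We use instead a transverse invariant measure.

\begin{proposition}\label{liouville}
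Suppose that some non-empty compact set is a union of leaves of dimension one. Then $G$ has a continuous affine isometric action on a real Hilbert space without fixed point.
\end{proposition}

\begin{proof}
Let $\Lambda$ be such a set. It is invariant under $\exp\cF$, hence under $G$, and $G$ preserves the lines $\rho(\cF)_y$ for $y\in\Lambda$. Fix a Riemannian metric, and let $\widetilde\Lambda$ be the compact set of unit vectors in these lines. Motion at unit speed along the leaves defines a continuous flow $\phi_t$ on $\widetilde\Lambda$. Choose a $\phi_t$-invariant probability $m$.

For $g\in G$ and $p\in\widetilde\Lambda$, put
$$J_g(p)=|Dg(p)|,\qquad g\cdot p=Dg(p)/J_g(p),\qquad\sigma_g(p,t)=\int_0^tJ_g(\phi_sp)\,ds.$$
Then $g\cdot\phi_tp=\phi_{\sigma_g(p,t)}(g\cdot p)$. We claim that, for every continuous function $f$,
\begin{equation}\label{measure}
\int f(g\cdot p)J_g(p)\,dm(p)=\int f\,dm.
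\end{equation}
The elements $g$ satisfying (\ref{measure}) form a closed subgroup. So it suffices to treat $g=\exp(sX)$, with $f$ the restriction of a smooth function on $TM$. On $\widetilde\Lambda$ we have $\rho(X)=k(p)\,p$ for a continuous function $k$ which is smooth along the flow. The derivative in $s$ of the integrand in (\ref{measure}) is the derivative along $\phi_t$ of $k(p)f(g\cdot p)J_g(p)$. Its integral vanishes, and the claim follows.

Thus $G$ acts on $\widetilde\Lambda\times\R$ by $(p,t)\mapsto(g\cdot p,\sigma_g(p,t))$, with Jacobian $J_g(p)J_g(\phi_tp)$ for the measure $m\otimes dt$. The operators
$$(T_g\xi)(p,t)=\xi\big(g\cdot p,\sigma_g(p,t)\big)\sqrt{J_g(p)J_g(\phi_tp)}$$
give a continuous orthogonal representation $g\mapsto T_{g^{-1}}$ on $L^2(m\otimes dt)$.

Take $\xi_0(p,t)=1/t$, which is not square integrable. As $t\to0$, both $\sigma_g(p,t)/t$ and the square root above equal $J_g(p)+O(t)$. So $T_g\xi_0-\xi_0$ is $O(1)$ near $t=0$. It is $O(1/|t|)$ at infinity. These bounds are locally uniform in $g$. By dominated convergence, we obtain a continuous affine isometric action on $\xi_0+L^2(m\otimes dt)$.

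Suppose that $\xi$ is a fixed point. The measure $\omega=\xi^2\,m\otimes dt$ is invariant, and finite on $\{|t|\ge\varepsilon\}$ for each $\varepsilon>0$. By compactness, there is $t_0>0$ such that the base points $y$ of $p$ and $y'$ of $\phi_tp$ are distinct whenever $0<|t|<t_0$.

Fix such a pair $(p,t)$. Choose $X\in\cF$ supported in a small flow box around $y$, whose closure misses $y'$, with $\rho(X)=f\partial_1$ there, $f\ge0$ and $f(y)>0$. The flow of $X$ fixes the points near $y'$, while $y$ is wandering and stays in the flow box. So a small neighbourhood of $(p,t)$ has pairwise disjoint images under the $\exp(kX)$, $k\ge0$, all contained in a single set $\{|t|\ge\varepsilon\}$. This neighbourhood is therefore $\omega$-null.

It follows that $\xi=0$ almost everywhere on $\{0<|t|<t_0\}$. This contradicts $\xi-\xi_0\in L^2$.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{main}
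Let $\cF$ be a singular foliation on a closed manifold, with no leaf of dimension zero, and let $G$ be its group. The following are equivalent:
\begin{enumerate}
\item no leaf has dimension one;
\item $G$ has a finite Kazhdan set contained in $\exp\cF$;
\item $G$ has property (T);
\item every continuous affine isometric action of $G$ on a real Hilbert space has a fixed point.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{relative} with $U=M$ shows that (a) implies (b), and (b) clearly implies (c). Delorme's theorem states that (c) implies (d) for every topological group \cite[Theorem 2.12.4]{BHV}.

The dimension of the leaves is lower semi-continuous. Since no leaf is a point, the union of the leaves of dimension one is compact. So (d) implies (a), by Proposition \ref{liouville}.
\end{proof}

\begin{remark}\label{points}
No criterion in terms of dimensions alone can cover leaves reduced to a point. If $M$ is a point, $G$ can be any connected Lie group. If $\cF$ consists of the vector fields vanishing at a point $y$ of a manifold of dimension at least two, no leaf has dimension one, but $g\mapsto\log\det D_yg$ maps $G$ onto $\R$. For such foliations we only prove Theorem \ref{relative} and Proposition \ref{liouville}.
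\end{remark}

\section{Applications}

\subsection{A uniform spectral gap}

Let $d\pi(X)$ be the skew-adjoint generator of $t\mapsto\pi(\exp tX)$. Since $\|\pi(\exp X)v-v\|\le\|d\pi(X)v\|$, Theorem \ref{relative} gives:

\begin{corollary}\label{gap}
Suppose that all leaves have dimension at least two. There are $X_1,\ldots,X_N\in\cF$ and $c>0$ such that
$$\sum_j\|d\pi(X_j)v\|^2\ge c\,\|v-P_Gv\|^2$$
for every representation $\pi$ of $G$ and every $v$ in the common domain of the $d\pi(X_j)$.\hfill$\square$
\end{corollary}

\subsection{Leaf-preserving diffeomorphisms}

Consider a foliation of $M$ in the sense of Stefan and Sussmann. Let $H$ be the group of end points of smooth isotopies tangent to its leaves, with the $C^\infty$ topology. This group need not be closed.

\begin{corollary}\label{stefan}
If no leaf is a point, $H$ has property (T) if and only if no leaf has dimension one.
\end{corollary}

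\begin{proof}
Let $\cF$ be the module of all vector fields tangent to the leaves. Then $\exp\cF\subset H\subset G$, and $H$ is dense in $G$.

Every representation $\pi$ of $H$ extends continuously to $G$. Indeed, if $h_k\to g$, then $h_k^{-1}h_l$ and $h_kh_l^{-1}$ tend to $1$, so $\pi(h_k)$ and its inverse converge strongly. A Kazhdan set of $G$ contained in $\exp\cF$ is therefore one for $H$. Conversely, the action of Proposition \ref{liouville} has no $H$-fixed point, by density.
\end{proof}

\begin{examples}
\begin{enumerate}
\item For a regular foliation of positive rank, $H$ has property (T) exactly when the rank is at least two.
\item Let $N\subset M$ be a closed connected submanifold with $0<\dim N<\dim M$. The group of end points of isotopies of $M$ preserving $N$ has property (T) exactly when $\dim N\ge2$.
\item Symplectic leaves have even dimension. So Corollary \ref{stefan} gives property (T) for the symplectic foliation of every nowhere vanishing Poisson structure on $M$.
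\end{enumerate}
\end{examples}

\subsection{Lie groupoids and gauge groups}

Take $\cF=\Gamma(A)$. Since $\Bis(\cG)$ is a Lie group with Lie algebra $\Gamma(A)$ \cite{SW}, the elements of its identity component are end points of smooth paths starting at the identity. So $G$ is that component.

\begin{corollary}
Let $\cG$ be a Hausdorff Lie groupoid over a closed manifold, with no orbit of dimension zero. The identity component of $\Bis(\cG)$ has property (T) if and only if no orbit has dimension one.\hfill$\square$
\end{corollary}

The bisections of the gauge groupoid of a principal bundle are the automorphisms of that bundle. We obtain:

\begin{corollary}
Let $P$ be a principal bundle over a closed connected manifold $M$ of positive dimension, with any Lie group as structure group. The identity component of $\operatorname{Aut}(P)$ has property (T) if and only if $\dim M\ge2$.\hfill$\square$
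\end{corollary}

This holds even when the structure group, such as $\R$ or $SL_2(\R)$, does not have property (T). In particular, when $\dim M\ge2$, no unbounded affine isometric action on a Hilbert space of the identity component of the gauge group, such as those of \cite{VGG}, extends continuously to the identity component of $\operatorname{Aut}(P)$.

\begin{thebibliography}{99}

\bibitem{AS} I. Androulidakis and G. Skandalis, The holonomy groupoid of a singular foliation, \emph{J. Reine Angew. Math.} 626 (2009), 1--37.

\bibitem{Be} M. B. Bekka, Kazhdan's property (T) for the unitary group of a separable Hilbert space, \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BIP} D. Burago, S. Ivanov and L. Polterovich, Conjugation-invariant norms on groups of geometric origin, \emph{Adv. Stud. Pure Math.} 52 (2008).

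\bibitem{Bu} M. Burger, Kazhdan constants for $SL(3,\mathbb Z)$, \emph{J. Reine Angew. Math.} 413 (1991).

\bibitem{Co} Y. de Cornulier, Kazhdan property for spaces of continuous functions, \emph{Bull. Belg. Math. Soc. Simon Stevin} 13 (2006).

\bibitem{Ib} T. Ibarluc\'{\i}a, Infinite-dimensional Polish groups and Property (T), \emph{Invent. Math.} 223 (2021).

\bibitem{Is} R. S. Ismagilov, \emph{Representations of Infinite-Dimensional Groups}, American Mathematical Society, 1996.

\bibitem{Na} A. Navas, Actions de groupes de Kazhdan sur le cercle, \emph{Ann. Sci. \'Ecole Norm. Sup.} 35 (2002).

\bibitem{PS} A. Pressley and G. Segal, \emph{Loop Groups}, Oxford University Press, 1986.

\bibitem{Ry} T. Rybicki, The identity component of the leaf preserving diffeomorphism group is perfect, \emph{Monatsh. Math.} 120 (1995).

\bibitem{SW} A. Schmeding and C. Wockel, The Lie group of bisections of a Lie groupoid, \emph{Ann. Global Anal. Geom.} 48 (2015).

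\bibitem{Sh} Y. Shalom, Bounded generation and Kazhdan's property (T), \emph{Publ. Math. IH\'ES} 90 (1999).

\bibitem{Su} H. J. Sussmann, Orbits of families of vector fields and integrability of distributions, \emph{Trans. Amer. Math. Soc.} 180 (1973).

\bibitem{VGG} A. M. Vershik, I. M. Gelfand and M. I. Graev, Representations of the group $SL(2,R)$, where $R$ is a ring of functions, \emph{Russian Math. Surveys} 28 (1973).

\bibitem{Za} M. Zambon, Singular subalgebroids, \emph{Ann. Inst. Fourier} 72 (2022).

\end{thebibliography}

\end{document}
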